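\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\Bbbk}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\U}{\operatorname{U}}

\title{Floer cohomologies of monotone Gelfand-Cetlin fibers\\
and Fukaya categories of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Floer cohomology of every monotone Lagrangian fiber of the Gelfand-Cetlin system on every monotone partial flag manifold, for all rank one local systems and in any characteristic. The non-zero objects correspond bijectively to the points of the spectrum of the quantum cohomology, and they split-generate the monotone Fukaya category. Homological mirror symmetry for all Grassmannians follows.
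\end{abstract}

\section{Introduction}

Let $F$ be a manifold of partial flags in $\C^n$, realized as the set of Hermitian matrices with a given spectrum. The eigenvalues $\lambda^{(m)}_1\ge\dots\ge\lambda^{(m)}_m$ of the upper-left $m\times m$ blocks form the \emph{Gelfand-Cetlin system} \cite{GS}. Throughout the paper the spectrum is the one in \eqref{eq:spec}, for which $[\omega]=c_1(F)$.

Fix an algebraically closed field $\K$. A \emph{point} of the quantum cohomology $QH(F)$ is a $\K$-algebra homomorphism $\chi\colon QH(F)\to\K$. The ring $QH(F)$ is a product of local rings $QH(F)_\chi$, and the split-closed derived monotone Fukaya category $D^\pi\mathcal F(F)$ decomposes accordingly. In general, the potential function of the torus fibers \cite{NNU} has too few critical points to account for all the summands. The following results are known.
\begin{itemize}
\item Nohara and Ueda \cite{NU} computed the Floer cohomologies of the non-torus Lagrangian fibers in $\operatorname{Fl}(3)$ and $\Gr(2,4)$. In $\Gr(2,4)$, a $\U(2)$-fiber generates the two missing summands.
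\item Evans and Lekili \cite{EL} showed that $\U(n)\subset\Gr(n,2n)$ split-generates in characteristic $2$ when $n$ is a power of $2$.
\item Cho, Kim and Oh classified the Lagrangian fibers \cite{CKO}. Cho and Kim \cite{CK} classified the monotone ones and proposed them as candidates for non-zero objects. Some non-torus fibers are known to be non-displaceable \cite{CKO2,YK}.
\item Castronovo \cite{Ca} found a non-zero object on the monotone torus of $\Gr(k,n)$ for each point at which no rectangular Schur polynomial vanishes. He deduced split-generation and homological mirror symmetry for prime $n$. For a recent algebraic treatment of the remaining points, see \cite{ChK}.
\end{itemize}

In this paper, we treat all flag manifolds and all points. A point $\chi$ determines a polynomial $u_\chi=1+u_1z+\dots+u_{n-1}z^{n-1}$ (see Section \ref{sc:points}), which is, up to conventions, the symbol of Peterson's Toeplitz matrix \cite{Ri}. Put
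\[
 \Delta_{i,j}=\det(u_{j+b-a})_{1\le a,b\le i},
\]
where $u_0=1$, $u_l=0$ for $l<0$, and $\Delta_{0,j}=1$. We prove the following two theorems.

\begin{theorem}\label{th:main1}
Let $L\subset F$ be a monotone Lagrangian fiber, with a fixed spin structure, and let $\rho$ be a rank one $\K$-local system on $L$.
\begin{enumerate}
\item The Floer cohomology $HF(L,\rho)$ of $(L,\rho)$ with itself is either zero or isomorphic to $H^*(L;\K)$ as a vector space.
\item In the second case, the closed-open map $QH(F)\to HF(L,\rho)$ is $a\mapsto\chi(a)\cdot1$ for a point $\chi$.
\item Every point $\chi$ comes from exactly one pair $(L_\chi,\rho_\chi)$ in this way.
\item $L_\chi$ is the fiber over $\lambda^{(m)}_i=m-i_--i_+$, where $i_-<i\le i_+$ are consecutive elements of $\{0\le l\le m\mid\Delta_{l,m-l}\ne0\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:main2}
The open-closed map sends the Hochschild homology of $CF(L_\chi,\rho_\chi)$ onto $QH(F)_\chi$. Hence the objects $(L_\chi,\rho_\chi)$ split-generate $D^\pi\mathcal F(F)$.
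\end{theorem}

The ring $QH(F)$ is not assumed to be semisimple, and it need not be so even over $\C$ (Example \ref{ex:sphere}).

Now let $F=\Gr(k,n)$ and $\K=\C$. The points correspond to the $k$-element sets $J$ of roots of $\zeta^n=(-1)^{k+1}$. Let $W$ be the superpotential of the Marsh-Rietsch mirror \cite{MR}.

\begin{corollary}\label{cr:Gr}
The following hold for all $0<k<n$.
\begin{enumerate}
\item The $\binom nk$ objects $(L_J,\rho_J)$ are mutually orthogonal split-generators, and their Floer cohomologies are non-degenerate Clifford algebras.
\item For each $w\in\C$, the summand $D^\pi\mathcal F(\Gr(k,n);w)$ is equivalent to the split-closed category of singularities of $W^{-1}(w)$.
\item Every Lagrangian fiber other than the $L_J$, monotone or not, has trivial Floer cohomology over the Novikov field for every weak bounding cochain.
\end{enumerate}
\end{corollary}

Non-monotone symplectic forms on $F$ are not treated here.

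The proof goes by induction on $n$. Two consecutive rows of a Gelfand-Cetlin pattern give a homogeneous Lagrangian correspondence between two flag manifolds. We show that its Floer theory relates the points of the two quantum cohomology rings by truncation of $u_\chi$. The induction step is a version, for products of spheres, of the Gysin sequences of Perutz \cite{Pe} and Biran and Khanevsky \cite{BK}, and it uses Fukaya's cyclic element \cite{Fu}. For Theorem \ref{th:main2} we extend $u_\chi$ to a reduced point of a larger flag manifold and then descend. The descent uses the nilpotence argument for Koszul complexes from \cite{EL}, and the automatic generation argument of Ganatra \cite{Ga} and Sanda \cite{Sa}.

\section{Monotone fibers of the Gelfand-Cetlin system}\label{sc:fibers}

\subsection{Flag manifolds}

For positive integers $k_1,\dots,k_r$ with sum $n$, let $F=F(k_1,\dots,k_r)$ be the set of Hermitian matrices which have the eigenvalue
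\begin{equation}\label{eq:spec}
 \nu_i=\sum_{l>i}k_l-\sum_{l<i}k_l
\end{equation}
with multiplicity $k_i$ for each $i$. Let $E_i$ be the corresponding eigenbundle. The subbundles $E_1\oplus\dots\oplus E_i$ are holomorphic, and $TF\cong\bigoplus_{i<l}\operatorname{Hom}(E_i,E_l)$. Hence the normalized Kostant-Kirillov form, extended by its tautological moment map, satisfies
\begin{equation}\label{eq:c1}
 [\omega]=-\sum_i\nu_i\,c_1(E_i)=c_1(F)
\end{equation}
in $\U(n)$-equivariant cohomology. We write $\overline F$ for $F$ with the opposite symplectic and complex structures. Complex conjugation of matrices is an isomorphism $F\cong\overline F$ which preserves each fiber.

\subsection{The Gelfand-Cetlin system}

Write $x\in F$ as $\left(\begin{smallmatrix}x'&v\\v^*&s\end{smallmatrix}\right)$ with $x'$ of size $n-1$, and let $v_\nu$ be the component of $v$ in the $\nu$-eigenspace of $x'$. Then
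\[
 \frac{\det(z-x)}{\det(z-x')}=z-s-\sum_\nu\frac{|v_\nu|^2}{z-\nu}.
\]
Let $m_\nu$ and $m'_\nu$ be the multiplicities of $\nu$ in $x$ and $x'$. By interlacing, the non-zero differences $m_\nu-m'_\nu$ are $1,-1,\dots,-1,1$ in this order. The formula shows that the matrices $x\in F$ with a given $x'$ form a product $\Sigma$ of spheres $S^{2m'_\nu-1}$, one for each $\nu$ with $m'_\nu=m_\nu+1$. The conjugacy class $F'$ of $x'$ satisfies
\begin{equation}\label{eq:dim}
 \dim F-\dim F'=\sum_\nu(m_\nu+m'_\nu)(1-m_\nu+m'_\nu)=2\dim\Sigma+2\sum_{m_\nu=m'_\nu}m_\nu .
\end{equation}
Thus, in a Lagrangian fiber, any two consecutive rows have multiplicities
\begin{equation}\label{eq:step}
 (h_0+1,\,h_1,\,h_2+1,\,\dots,\,h_{2p}+1)\quad\text{and}\quad(h_0,\,h_1+1,\,h_2,\,\dots,\,h_{2p})
\end{equation}
for a sequence $h=(h_0,\dots,h_{2p})$ of non-negative integers (cf.\ \cite{CKO}). We call $h$ a \emph{step}. Formula \eqref{eq:spec} gives the same numbers $\nu_0>\dots>\nu_{2p}$ for both sequences in \eqref{eq:step}, and
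\[
 d_j:=\nu_{j-1}-\nu_j=h_{j-1}+h_j+1 .
\]
The steps between all the rows determine the face of the Gelfand-Cetlin polytope. Hence the relative interior of each Lagrangian face contains a point all of whose rows have the form \eqref{eq:spec}. Its fiber is monotone by Lemma \ref{lm:L} below. By \cite[Theorem B]{CK}, each Lagrangian face carries exactly one monotone fiber over its relative interior. So these are all the monotone Lagrangian fibers.

\subsection{The correspondence of a step}

Fix a step, and let $F$ and $F'$ be the flag manifolds of the two sequences \eqref{eq:step}. We index their eigenbundles $E_j,E'_j$ by $0\le j\le2p$, allowing rank zero. Put $G=\U(n-1)$ and
\[
 M=F\times\overline{F'},\qquad C=\{(x,x')\in M\mid x'\text{ is the upper-left block of }x\}.
\]
The projection $\pi\colon C\to F'$ is the fiber product of the sphere bundles of the $E'_j$ with $j$ odd, with tautological sections $v_j=v_{\nu_j}$. Hence $C\cong G/H$, where $H=\prod_j\U(h_j)$. It is an orbit in the zero level of the moment map, so it is Lagrangian by \eqref{eq:dim}. Its tangent bundle is stably and equivariantly the pull-back of a complex bundle on $F'$. This gives $C$ an orientation, and a relative spin structure whose background class comes from $F'$.

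Consider the holomorphic bundles $V_j=\bigoplus_{i<j}E_i\subset\C^n$ and $W_j=\bigoplus_{i\ge j}E'_i\subset\C^{n-1}$ on $M$. For $1\le j\le 2p$, let $D_j$ be the divisor of the determinant of
\[
 V_j\to\C^n/W_j\quad(j\text{ odd}),\qquad V_j\to\C^n/(W_j\oplus\C e_n)\quad(j\text{ even}).
\]
These are equivariant maps between bundles of equal rank. Put $D_0=D_{2p+1}=\emptyset$ and $U_j=M\setminus(D_j\cup D_{j+1})$.

\begin{lemma}\label{lm:div}
\begin{enumerate}
\item The divisors $D_1,\dots,D_{2p}$ are disjoint from $C$ and give a basis of $H^2(M,C;\Z)$. For $\beta\in H_2(M,C)$ one has $\omega(\beta)=\mu(\beta)/2=\sum_jd_j\,\beta\cdot D_j$.
\item On $U_j$, the bundles $E_j$ and $E'_j$ are stably and equivariantly isomorphic.
\item For odd $j$, the section $v_j$ extends to a nowhere vanishing invariant section of $E'_j$ on $U_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x,x')\in C$. The form $\langle xy,y\rangle$ is at least $\nu_{j-1}|y|^2$ on $V_j$ and at most $\nu_j|y|^2$ on $W_j$, so $V_j\cap W_j=0$. In the same way $\bigoplus_{i\ge j}E_i$ and $\bigoplus_{i<j}E'_i$ meet trivially. These are the orthogonal complements of $V_j$ and $W_j\oplus\C e_n$. Hence $C\cap D_j=\emptyset$ for both parities of $j$.

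Since $H^{\le1}(M,C)=0$ and $H^1(BH)=0$, we have
\[
 H^2(M,C)=H^2_G(M,C)=\ker\bigl(H^2_G(M)\to H^2(BH)\bigr).
\]
This kernel is generated by $\xi_j=c_1(E'_j)-c_1(E_j)$, with the single relation $\sum_j\xi_j=0$. The class of $D_j$ is $\sum_{i<j}\xi_i$. By \eqref{eq:c1}, both $\omega$ and $\mu/2$ correspond to $\sum_j\nu_j\xi_j=\sum_jd_j[D_j]$. This proves (1).

Away from $D_j$, the bundle $V_j$ is stably isomorphic to $\bigoplus_{i<j}E'_i$. Comparing $j$ with $j+1$ gives (2).

For (3), project $e_n$ to $W_j$ along $V_j$, and then to $W_j/W_{j+1}=E'_j$. The result vanishes only if $e_n\in V_j+W_{j+1}$, and such a point lies on $D_{j+1}$. On $C$ this section is invariant, so it is a non-zero constant multiple of $v_j$.
\end{proof}

Let $L\subset F$ be a Lagrangian fiber all of whose rows have the form \eqref{eq:spec}, with top step $h$. Then $L=\pi^{-1}(L')$ for a fiber $L'\subset F'$ of the same kind. We also regard $L$ as the clean intersection of $C$ and $L\times L'$ in $M$, and put $\Gamma=H_2(M,L)$.

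\begin{lemma}\label{lm:L}
\begin{enumerate}
\item $TL$ and the bundles $E_j|_L$ are stably trivial, and $L$ is monotone.
\item The map $\Gamma\to H_2(F,L)$ is surjective with kernel $H_2(F')$.
\item The map $\Gamma\to\Z^{2p}\oplus H_2(F',L')$, given by the numbers $\beta\cdot D_j$ and the projection, is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Stable triviality follows by induction from Lemma \ref{lm:div}(2) and the description of $\pi$. Hence $H_2(L)\to H_2(M)$ is zero. So $\Gamma$ is an extension of $H_1(L)$ by $H_2(F)\oplus H_2(F')$, which gives (2). The Maslov classes of $C$ and $L\times L'$ agree on $\Gamma$, because the intersection is clean. Therefore $\omega=\mu/2$ on $H_2(F,L)$ by induction.

Let $\beta$ be in the kernel in (3). Then $\partial\beta$ comes from a fiber $\Sigma=\pi^{-1}(x')$. Since $H_2(F')$ injects into $H_2(F',L')$, the class $\beta$ comes from $H_2(F\times\{x'\},\Sigma)$. The winding numbers of its boundary around the circle factors of $\Sigma$ are its pairings with the relative Euler classes of the line bundles $(E'_j,v_j)$. These vanish by Lemma \ref{lm:div}(1), so $\beta\in H_2(F)$. The classes $[D_j]|_F=-c_1(V_j)$ span $H^2(F)$, so $\beta=0$.
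\end{proof}

\section{Points of the quantum cohomology}\label{sc:points}

For monic polynomials $a_i(z)$ we write
\begin{equation}\label{eq:cf}
 [a_1,\dots,a_r;q]=a_1-\cfrac{q_1}{a_2-\cfrac{q_2}{\ddots-\cfrac{q_{r-1}}{a_r}}}=\frac PQ .
\end{equation}
Here $P=P_r$ is defined by $P_0=1$, $P_1=a_1$ and $P_i=a_iP_{i-1}-q_{i-1}P_{i-2}$, and $Q$ is the numerator of the fraction which starts with $a_2$.

Let $QH(F;\sigma)$ be the quantum cohomology in which spheres are weighted by a homomorphism $\sigma\colon H_2(F)\to\K^*$. Let $a_i=z^{k_i}+c_1(E_i)z^{k_i-1}+\dots+c_{k_i}(E_i)$, and let $q_i$ be $(-1)^{k_i}$ times the weight of the $i$-th Schubert line.

\begin{theorem}[{\cite{AS}, \cite[Theorems 1 and 2]{Ki}, \cite{CF}}]\label{th:Kim}
The ring $QH(F;\sigma)$ is generated by the coefficients of the $a_i$, with the relation $P=z^n$. In $\U(n)$-equivariant quantum cohomology, $P$ is the equivariant Chern polynomial of $\C^n$.
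\end{theorem}

The same holds for $\overline F$, with the sign $(-1)^{k_{i+1}}$ in $q_i$.

By Euclid's algorithm, a quotient $P/Q$ of coprime monic polynomials with $\deg P>\deg Q$ has a unique expansion \eqref{eq:cf} with $\deg a_i>0$ and $q_i\in\K^*$. Therefore $u_\chi=Q/Q(0)$ defines a bijection from the triples $(F,\sigma,\chi)$, where $F$ consists of flags in $\C^n$ and $\chi$ is a point of $QH(F;\sigma)$, to the polynomials $u$ with $u(0)=1$ and $\deg u<n$. We call \eqref{eq:cf} the \emph{expansion of $(u,n)$}. The isomorphism $F\cong\overline F$ replaces $u(z)$ with $u(-z)$, which changes the $\Delta_{i,j}$ only by signs.

The next two lemmas are classical in the theory of Pad\'e tables (cf.\ \cite{Gr}). Write $Q/P=\sum_{l\ge1}s_lz^{-l}$, $\mathcal H_l=\det(s_{a+b-1})_{1\le a,b\le l}$ and $n_i=k_1+\dots+k_i$.

\begin{lemma}\label{lm:Hankel}
Each $\mathcal H_{n_i}$ is a monomial in the $q$'s up to sign, and the other $\mathcal H_l$ with $0<l\le n$ vanish. If $P=z^n$, then $\mathcal H_l=\pm Q(0)^l\Delta_{l,n-l}$.
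\end{lemma}

\begin{proof}
The $\mathcal H_l$ are the leading principal minors of the form which sends a pair $(f,g)$ of polynomials to the coefficient of $z^{-1}$ in $fgQ/P$. The non-polynomial part of $P_{i-1}Q/P$ begins with $q_1\cdots q_{i-1}z^{-n_i}$. So the form is block diagonal in the monic basis $z^eP_{i-1}$, $0\le e<k_i$. The $i$-th block is zero above its antidiagonal and equals $q_1\cdots q_{i-1}$ on it. For the last claim, reverse the order of the columns.
\end{proof}

Consider a step $h$, monic polynomials $b_j$ of degree $h_j$, and $t_1,\dots,t_{2p}\in\K^*$. Put $t_0=t_{2p+1}=0$ and
\begin{equation}\label{eq:ell}
 \ell_j=zb_j-\kappa_j,\qquad\kappa_j=\delta_{h_{j-1},0}\,t_j+\delta_{h_{j+1},0}\,t_{j+1}.
\end{equation}
From each of the sequences
\[
 (\ell_0,b_1,\ell_2,\dots,\ell_{2p}),\qquad(b_0,\ell_1,b_2,\dots,b_{2p})
\]
we form a continued fraction \eqref{eq:cf} by deleting the entries equal to $1$. Between neighboring survivors we put $q=t_j$ if their indices are $j-1,j$, and $q=t_jt_{j+1}$ if their indices are $j-1,j+1$. We call the results the \emph{upper} and the \emph{lower contraction} of $(h,b,t)$.

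\begin{lemma}\label{lm:qd}
For $n\ge2$, the expansion of $(u,n)$ is the upper contraction of a unique triple $(h,b,t)$. The lower contraction of this triple is the expansion of $(u\bmod z^{n-1},\,n-1)$.
\end{lemma}

\begin{proof}
The identity
\[
 f-\frac{t}{1-t'/g}=(f-t)-\frac{tt'}{g-t'}
\]
shows that the upper contraction equals $[zb_0,b_1,zb_2,\dots,zb_{2p};t]$. For $z=w^2$ this is $w\cdot[wb_0(w^2),\dots,wb_{2p}(w^2);t]$. So we are asking for the expansion of $w^{2n-1}/Q(w^2)$. Its partial quotients lie in $w\K[w^2]$. Their number is odd, since their degrees add up to $2n-1$. This proves the first claim.

Division by $z$ gives $z^{n-1}/Q=[b_0,zb_1,b_2,\dots,b_{2p};t]$. If $h_0>0$, then $\deg Q<n-1$ and this is the lower contraction. If $h_0=0$, write it as $1-t_1/g$. Then $\deg Q=n-1$, and the lower contraction is $g-t_1=t_1z^{n-1}/(Q-z^{n-1})$.
\end{proof}

A point is called \emph{reduced} if its local ring is $\K$.

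\begin{lemma}\label{lm:ext}
Let $\K$ be $\C$ or the algebraic closure of a finite field. For every $(u,n)$ there is a pair $(\tilde u,N)$, with $N\ge n$ and $\tilde u\equiv u\bmod z^n$, which corresponds to a reduced point.
\end{lemma}

\begin{proof}
If $d\ge n$ is invertible in $\K$, then $u/z^d$ has finitely many critical values. So $u+cz^d$ has $d$ distinct non-zero roots for general $c$.

In positive characteristic, let $\tilde u$ be such a polynomial. Its monic multiple $Q$ divides $z^N-1$ for some $N>d$ prime to the characteristic. Then $z^N/Q=[a_1,Q;-1]$ with $a_1Q=z^N-1$. A factorization into coprime monic factors has no first order deformations, so the point is reduced.

Over $\C$, take $d=n+1$. Consider the tuples of distinct $x_i\in\C^*$ with $\tilde u:=\prod_{i=1}^d(1+x_iz)\equiv u\bmod z^n$. This non-empty set is defined by fixing the first $n-1$ power sums. By Vandermonde's determinant, it is a smooth surface on which any two $x_i$ are local coordinates. Hence we can arrange $|x_1|>\dots>|x_d|$. The Jacobi-Trudi and bialternant formulas give
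\[
 \Delta_{N-j,j}=s_{((N-j)^j)}(x)=\sum_{|I|=j}\frac{\prod_{i\in I}x_i^{N+d-2j}}{\prod_{i\in I,\,l\notin I}(x_i-x_l)}\qquad(0\le j\le d).
\]
The term $I=\{1,\dots,j\}$ dominates as $N\to\infty$, and $Q(0)=(x_1\cdots x_d)^{-1}$. So $\mathcal H_{N-j}\ne0$ for large $N$, and
\[
 N^{-1}\,\mathrm d\log\mathcal H_{N-j}\longrightarrow-\,\mathrm d\log(x_{j+1}\cdots x_d)\qquad(0\le j<d).
\]
Thus these $d$ differentials on $\C^d$ are independent at $x$ for large $N$. A first order deformation of the point fixes the $q$'s, and hence the $\mathcal H_{N-j}$ by Lemma \ref{lm:Hankel}. It therefore fixes $x$, that is, $Q$. By Euclid's algorithm it fixes the $a_i$.
\end{proof}

\begin{example}
For $\Gr(k,n)$ over $\C$, the relation is $a_1a_2=z^n+(-1)^k$. All points are reduced, and $J$ is the set of roots of $a_1$. We have $u\equiv\prod_{\zeta\in J}(1-z/\zeta)^{-1}\bmod z^n$, so $\Delta_{i,j}$ is the complex conjugate of $s_{(j^i)}(J)$.

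If $J=\{\zeta,\eta\zeta\}$, then $\Delta_{1,m-1}=0$ exactly when $\eta^m=1$. So $\Gr(2,n)$ has one fiber with non-trivial Floer cohomology for each divisor $e>1$ of $n$. It has the Betti numbers of $(S^3)^{n/e-1}\times T^{2n-1-3n/e}$ and carries $n\varphi(e)/2$ non-zero objects. The case $n=4$, $e=2$ is the $\U(2)$-fiber of \cite{NU}.
\end{example}

\begin{example}\label{ex:sphere}
The step $(0,n-2,0)$ gives a Lagrangian sphere in $F(1,n-2,1)$. The lower contraction equals $z^{n-1}$ only if $q_1+q_2=0$. So the Floer cohomology of the sphere is non-zero exactly when $(-1)^n=1$ in $\K$. For $n=3$ and $\K=\C$ this is the vanishing found in \cite{NU}. For $n=4$ the point is $(a_1,a_2,a_3)=(z,z^2,z)$. It is not reduced, since it has the first order deformation $(z+\epsilon,\,z^2-2\epsilon z,\,z+\epsilon)$.
\end{example}

\section{Floer cohomologies of monotone fibers}\label{sc:HF}

We use pearly trajectories \cite{BC,BC2}, together with their versions for families, clean intersections and quilts. All Lagrangians below are closed, connected, oriented and monotone, and all ambient manifolds are simply connected. We take the standard transversality, compactness and gluing theory of this setting for granted.

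Let $L\subset X$ be relatively spin, and let $\rho\colon H_2(X,L)\to\K^*$ be a homomorphism, which we call a \emph{weight}. The pearl complex $CF_T(L,\rho)$ is a finite free graded complex over $\K[T]$, where $\deg T=2$. A class $\beta$ is counted with the factor $\rho(\beta)T^{\mu(\beta)/2}$. Modulo $T$, the complex is the Morse complex, and its product is the cup product. Our Morse functions have a single local minimum, denoted by $1$. We omit the subscript $T$ after setting $T=1$.

For a cycle $Z$ in $X$, the cochain $\CO_L(Z)$ counts pearly trajectories which start with a possibly constant disk having an interior point on $Z$. This gives a unital ring homomorphism $QH(X;\sigma)\to HF(L,\rho)$. Here $\sigma$ is the restriction of $\rho$ to $H_2(X)$, multiplied by the sign given by the background class. A change of the relative spin structure amounts to multiplying $\rho$ by a $\pm1$-valued character \cite[Chapter 8]{FOOO}.

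We call $(L,\rho)$ \emph{wide} if the reduction $HF_T(L,\rho)\to H^*(L;\K)$ is surjective. In that case multiplication by $T$ is injective on $HF_T$. So $HF_T$ is free, and $HF(L,\rho)\cong H^*(L;\K)$.

We prove Theorem \ref{th:main1} for all weights, with $QH(F;\sigma)$ in place of $QH(F)$. Local systems are the weights with $\sigma=1$. The statements for $F$ and $\overline F$ are equivalent.

\subsection{Holomorphic disks in $(M,C)$}

The line bundle $\mathcal O(D_j)$ is globally generated, and $D_j$ misses $C$. So every component of a stable holomorphic disk meets $D_j$ non-negatively. Suppose that the total intersection number is zero. Then the disk components miss $D_j$, and each sphere component either misses $D_j$ or lies in it. By connectedness, the whole curve misses $D_j$.

Only finitely many Maslov indices will matter. By Gromov compactness, there is a neighborhood of $D_j$ such that the following holds for all almost complex structures close to the standard one:
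\begin{equation}\label{eq:pos}
 \text{every stable disk has $\beta\cdot D_j\ge0$, and it avoids the neighborhood if $\beta\cdot D_j=0$.}
\end{equation}
We use such a structure for $C$. The same statement holds in a bundle with fiber $(M,C)$, structure group $G$ and compact base.

\subsection{Relations in the Floer cohomology of $C$}

Let $a_j,a'_j$ be the Chern polynomials of $E_j,E'_j$. Let $b_j$ be the one of degree $h_j$, and let $\ell_j$ be the one of degree $h_j+1$. For odd $j$, let $Z_j$ be the zero set of a generic section of $E'_j$ on $M$ which agrees with the section in Lemma \ref{lm:div}(3) outside a small neighborhood of $D_j\cup D_{j+1}$.

\begin{proposition}\label{pr:C}
There are signs $\epsilon_j=\pm1$ such that the following hold for every $t\in(\K^*)^{2p}$ and the weight $\tau_t(\beta)=\prod_j(\epsilon_jt_j)^{\beta\cdot D_j}$ on $C$.
\begin{enumerate}
\item The parameters $q$ of $F$ and of $\overline{F'}$ are those of the upper and of the lower contraction.
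\item $\CO_C(\ell_j)=z\,\CO_C(b_j)-\kappa_j$ in $HF(C,\tau_t)[z]$.
\item For odd $j$, one has $\CO_C(Z_j)=-\kappa_jT^{h_j+1}\cdot1$ at the cochain level.
\end{enumerate}
\end{proposition}

\begin{proof}
We first regard the $t_j$ as variables of degree $2d_j$, and count $\beta$ with the factor $\prod_jt_j^{\beta\cdot D_j}$. By \eqref{eq:pos}, the theory is defined over $\Z[t]$.

Let $B$ be a large Grassmannian approximating $BG$, and let $C_B\subset M_B$ be the associated bundles over $B$. Consider the pearl complex of a Morse function on $C_B$, formed with disks contained in the fibers (cf.\ \cite{KLZ,Caz}). Its cohomology $S$, over $\mathbb Q[t]$, receives a ring homomorphism $\CO$ from the equivariant quantum cohomology of $M$.

Take $B$ so large that $H^*(C_B)=H^*(BH)$ in degrees at most $2n+1$. The ring $H^*(BH)$ is the polynomial ring on the coefficients of the $b_j$, and it lies in even degrees. So the spectral sequence of the $t$-adic filtration degenerates in degrees at most $2n$. In these degrees, $S$ is therefore the polynomial ring over $\mathbb Q[t]$ on the coefficients of the $\CO(b_j)$. We now omit $\CO$ from the notation.

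\emph{Step 1: the form of the relations.}
By Lemma \ref{lm:div}(2), each coefficient of $\ell_j-zb_j$ is represented by a cycle close to $(D_j\cup D_{j+1})_B$. For odd $j$, we represent the constant term by the family version of $Z_j$. These cycles have codimension at most $2h_j+2$. By \eqref{eq:pos}, a disk which meets one of them has Maslov index at least $2\min(d_j,d_{j+1})\ge2h_j+2$. Comparing degrees, we obtain
\begin{equation}\label{eq:form}
 \ell_j=zb_j-\alpha_jt_j-\gamma_jt_{j+1}.
\end{equation}
Here $\alpha_j=0$ unless $h_{j-1}=0$, and $\gamma_j=0$ unless $h_{j+1}=0$. The integers $\alpha_j,\gamma_j$ count disks through the minimum of the Morse function, and all of these lie in one fiber. So the same argument gives \eqref{eq:form} for $C$ itself, with the same integers, and at the cochain level for the chosen cycles.

\emph{Step 2: the constants.}
The Schubert line between the blocks $j-1$ and $j$ has weight $\pm t_j$. If the block $j$ has rank zero, the line between $j-1$ and $j+1$ has weight $\pm t_jt_{j+1}$. Let $P$ and $P'$ be the numerators for $F$ and $\overline{F'}$. We have $\C^n=\C^{n-1}\oplus\C$ as a $G$-module. So Theorem \ref{th:Kim}, with the product and restriction rules of \cite{Ki}, gives
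\begin{equation}\label{eq:PP}
 P=zP'.
\end{equation}
After substituting \eqref{eq:form}, this is an identity between polynomials in independent variables.

Set all $t$'s except $t_j$ to zero. Cancelling $z^p\prod_{i\ne j-1,j}b_i$ from \eqref{eq:PP}, we get
\[
 (zb_{j-1}-\gamma_{j-1}t_j)\,b_j-st_j=b_{j-1}\,(zb_j-\alpha_jt_j)-s't_j .
\]
Here $s=\pm1$ is the sign in the quantum parameter if $h_j>0$, and $s=0$ if $h_j=0$. The number $s'$ depends on $h_{j-1}$ in the same way. Hence
\[
 \epsilon_j:=\gamma_{j-1}+s=\alpha_j+s' ,
\]
and at most one term of each sum is non-zero. In particular, $\epsilon_j=\pm1$ unless $h_{j-1}=h_j=0$.

Next let $0<j<2p$ and $h_j=0$. Let $\eta\,t_jt_{j+1}$, with $\eta=\pm1$, be the corresponding quantum parameter. Set all $t$'s except $t_j$ and $t_{j+1}$ to zero, and cancel $z^{p-1}\prod_{|i-j|>1}b_i$. One side of \eqref{eq:PP} becomes $\ell_{j-1}\ell_{j+1}-\eta\,t_jt_{j+1}$, and the other side is still divisible by $z$. Putting $z=0$ gives
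\[
 \eta=\gamma_{j-1}\alpha_{j+1}=\epsilon_j\epsilon_{j+1}.
\]
It follows that $\epsilon_j=\pm1$ for every $j$. The substitution $t_j\mapsto\epsilon_jt_j$ turns all non-zero constants $\alpha,\gamma,s,s',\eta$ into $1$, which proves the proposition.
\end{proof}

\subsection{Floer cohomologies of the fibers}\label{sc:induction}

Let $L=\pi^{-1}(L')$ be as in Lemma \ref{lm:L}. Give $L$ its spin structure. Give $L'\subset\overline{F'}$ a relative spin structure with the background class used for $C$, which is possible by Lemma \ref{lm:L}(1). These choices determine an orientation local system $o\colon H_1(L)\to\{\pm1\}$ on the clean intersection $C\cap(L\times L')=L$. We say that weights $\rho$ on $L$ and $\rho'$ on $L'$ are \emph{related by $t$} if
\begin{equation}\label{eq:related}
 \tau_t(\beta)=o(\partial\beta)\,\rho(\beta)\,\rho'(\beta)\qquad\text{for all }\beta\in\Gamma .
\end{equation}
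By Lemma \ref{lm:L}(2), a pair $(t,\rho')$ with $\tau_t=\rho'$ on $H_2(F')$ determines a unique $\rho$. Every $\rho$ arises in this way, by Lemma \ref{lm:L}(3) and the divisibility of $\K^*$.

Assume \eqref{eq:related}, and let $\cD_T$ be the Morse-Bott Floer complex of the pair $(C,L\times L')$ \cite{FOOO,Sc}. It counts gradient lines in $L$ interrupted by holomorphic strips. Condition \eqref{eq:related} says that its coefficient system on $L$ is trivial. Since $L$ is connected and $M$ is simply connected, a non-constant strip has positive even Maslov index. So $\cD_T$ is graded over $\K[T]$, and it reduces to the Morse complex of $L$ modulo $T$.

By degree, $d1=0$. The operator $d^2$ is multiplication by the difference of the two disk potentials, so it vanishes as well. The complexes of $C$, $L$ and $L'$ act unitally on $\cD_T$, by attaching a pearly trajectory to the boundary. The map $CF_T(L)\to\cD_T$, $x\mapsto1\cdot x$, is a quasi-isomorphism, since it is one modulo $T$. Thus
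\begin{equation}\label{eq:free}
 H(\cD_T)\text{ is a free $HF_T(L,\rho)$-module on the generator }1 .
\end{equation}
Define $\iota\colon HF_T(L')\to HF_T(L)$ by $a\cdot1=1\cdot\iota(a)$. Modulo $T$, this map is $\pi^*$.

We also need the usual homotopy which moves a closed insertion across a strip. Let $Z$ and $Z'$ be cycles in $M$ and $F'$, and let $Y$ be a chain with $\partial Y=Z-F\times Z'$. Define $\Xi\colon\cD_T\to\cD_T$ by counting trajectories with an interior marked point, of three kinds:
\begin{itemize}
\item the point lies between the $C$-side and the middle line of a strip, and maps to $Z$;
\item the point lies on the middle line, and maps to $Y$;
\item the point lies between the middle line and the other side, and maps to $F\times Z'$.
\end{itemize}
When the point reaches a side, it passes to a disk on $C$ or on $L'$. There the moduli space is continued by inserting a pearly trajectory between this disk and the strip. The boundaries of the one-dimensional moduli spaces give
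\begin{equation}\label{eq:htpy}
 (d\Xi+\Xi d)(y)=\CO_C(Z)\cdot y-\CO_{L'}(Z')\cdot y .
\end{equation}
In particular, the actions of $QH(\overline{F'})$ on $H(\cD)$ through $C$ and through $L'$ agree. The same holds for the actions of $QH(F)$ through $C$ and through $L$.

\begin{proposition}\label{pr:step}
Assume Theorem \ref{th:main1} for $\overline{F'}$, and let $\rho$ and $\rho'$ be related by $t$. Then the following are equivalent.
\begin{enumerate}
\item $HF(L,\rho)\ne0$.
\item $HF(L',\rho')\ne0$, and its point $\chi'$ is the lower contraction of $(h,b,t)$ for some $b$.
\end{enumerate}
In this case $(L,\rho)$ is wide, and $\CO_L=\chi\cdot1$, where $\chi$ is the upper contraction of $(h,b,t)$.
\end{proposition}

\begin{proof}
Assume (1). By \eqref{eq:free}, $H(\cD)$ is a non-zero unital module over $HF(L',\rho')$. Hence $HF(L',\rho')\ne0$, and $QH(\overline{F'})$ acts on $H(\cD)$ by the scalars $\chi'$. For each $j$, one of $b_j,\ell_j$ comes from $F'$. So Proposition \ref{pr:C}(2) shows that the coefficients of all $b_j$ and $\ell_j$ act by scalars, and that these scalars satisfy \eqref{eq:ell}. Together with Proposition \ref{pr:C}(1), this gives (2). By \eqref{eq:free}, it also gives the formula for $\CO_L$.

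Assume (2), and let $j$ be odd. The Euler class $e_j=\ell_j(0)$ of $E'_j$ satisfies $\chi'(e_j)=-\kappa_j$. It vanishes on $L'$ by Lemma \ref{lm:L}(1), so it is represented by a cycle $Z'_j$ in $F'\setminus L'$. Put
\begin{equation}\label{eq:ZZ}
 Z=Z_j+\kappa_jT^{h_j+1}[M],\qquad Z'=Z'_j+\kappa_jT^{h_j+1}[F'] .
\end{equation}
Choose $Y$ with $\partial Y=Z_j-F\times Z'_j$, and let $\Xi_j$ be the resulting operator.

By Proposition \ref{pr:C}(3), we have $\CO_C(Z)=0$. The cocycle $\CO_{L'}(Z')$ is homogeneous and divisible by $T$, and its class vanishes at $T=1$. Since $HF_T(L')$ is free, we can write $\CO_{L'}(Z')=dy_j$ with $y_j$ divisible by $T$. By \eqref{eq:htpy}, the element $\Xi_j(1)+y_j\cdot1$ is closed. Define $x_j\in HF_T(L)$, of degree $2h_j+1$, by
\begin{equation}\label{eq:xj}
 1\cdot x_j=[\,\Xi_j(1)+y_j\cdot1\,].
\end{equation}

Modulo $T$, only constant curves contribute. The cycles $Z_j$ and $F\times Z'_j$ miss $L$, so $x_j$ reduces to the class dual to $Y\cap L$, up to sign. Restrict this class to a fiber $\Sigma=\pi^{-1}(x')\subset F\times\{x'\}$. Since $x'\notin Z'_j$, its coboundary in $H^*(F,\Sigma)$ is, up to sign, the relative Euler class of the trivial bundle $E'_j|_{x'}$ with the section $v_j$. The coboundary map is injective in odd degrees, because $H^{\mathrm{odd}}(F)=0$. Hence the restriction is the generator coming from the $j$-th sphere of $\Sigma$.

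Let $a$ run over a homogeneous basis of $HF_T(L')$, and let $x_I$ run over the ordered products of distinct $x_j$. By the Leray-Hirsch theorem, the elements
\begin{equation}\label{eq:basis}
 \iota(a)\,x_I
\end{equation}
reduce to a basis of $H^*(L;\K)$. Hence $(L,\rho)$ is wide, and \eqref{eq:basis} is a basis of $HF_T(L,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main1}]
We use induction on $n$, the case $n=1$ being trivial. Parts (1) and (2) follow from Proposition \ref{pr:step}.

Let $\chi$ be a point, and let $(h,b,t)$ be the triple given by Lemma \ref{lm:qd}. By induction, the lower contraction comes from a unique pair $(L',\rho')$. By Proposition \ref{pr:C}(1), we have $\tau_t=\rho'$ on $H_2(F')$. Let $L=\pi^{-1}(L')$, and let $\rho$ be related to $\rho'$ by $t$. Then $(L,\rho)$ gives $\chi$, by Proposition \ref{pr:step}.

Conversely, let $(L,\rho)$ be any pair which gives $\chi$. Choose $t$ and $\rho'$ which satisfy \eqref{eq:related}. By Proposition \ref{pr:step} and the uniqueness in Lemma \ref{lm:qd}, the point $\chi$ determines $h$, $t$ and $\chi'$. Hence it determines $(L',\rho')$, and then $(L,\rho)$. This proves (3).

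The construction shows that the multiplicities in the $m$-th row of $L_\chi$ are the degrees of the $a_i$ in the expansion of $(u_\chi\bmod z^m,\,m)$. So (4) follows from Lemma \ref{lm:Hankel} and \eqref{eq:spec}.
\end{proof}

\section{Split-generation}

Let $A$ be the $\Z/2$-graded $A_\infty$-algebra $CF(L_\chi,\rho_\chi)$, where $\chi$ is a point of $QH=QH(F;\sigma)$. It is called \emph{smooth} if its diagonal bimodule is perfect. We use the following results. Their proofs are not affected by weighting curves by their homology classes.
\begin{itemize}
\item $\CO\colon QH\to HH^*(A)$ is a unital ring homomorphism, and $\OC\colon HH_*(A)\to QH$ is a $QH$-module homomorphism. The functional $\int a=\langle\OC(a),1\rangle$ gives a non-degenerate pairing $\int ab$ on $H(A)$ \cite[Section 2]{Sh}.
\item Up to sign, $\OC$ takes the Mukai pairing to the Poincar\'e pairing \cite[Appendix B]{Ga}. For $a,b\in H(A)$, the Mukai pairing is the supertrace of $y\mapsto\pm ayb$.
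\item If $A$ is smooth, the Mukai pairing is non-degenerate \cite{Shk,Ga}.
\item If $\OC$ hits the unit of a summand of $QH$, then the objects involved split-generate the corresponding summand of the Fukaya category \cite{Ab,Sh}.
\end{itemize}
By Theorem \ref{th:main1}(2), the unit $1_\chi$ of $QH_\chi$ maps to an invertible idempotent of $HH^*(A)$, that is, to $1$. So $\CO$ factors through $QH_\chi$, and the image of $\OC$ is a non-zero ideal of $QH_\chi$.

\subsection{The case of a reduced point}

\begin{lemma}\label{lm:red}
If $\chi$ is reduced, then $A$ is smooth. If moreover $\K=\C$, then $H(A)$ is a non-degenerate Clifford algebra on $s$ generators, where $s\equiv\dim L_\chi\bmod2$.
\end{lemma}

\begin{proof}
We have $\OC(a)=(\int a)\,1_\chi/\langle1_\chi,1\rangle$. Hence
\[
 \operatorname{str}(y\mapsto\pm ayb)=c\int a\int b\qquad\text{with }c\ne0 .
\]
If $a$ is in the Jacobson radical, the operator on the left is nilpotent. So $\int$ vanishes on the radical, which is then zero by non-degeneracy. (The radical is graded unless the characteristic is $2$, where there are no signs.) Thus $H(A)$ is semisimple, and hence projective as a bimodule over itself. It follows that $A$ is a direct summand of the bimodule $A\otimes A$, so it is smooth.

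Taking $a$ and $b$ in different graded blocks shows that there is only one block. The algebra $H(A)$ has dimension $2^s$, where $s$ is the number of odd spheres from which $L_\chi$ is built. For $s>0$, its even and odd parts have the same dimension. A simple complex superalgebra with these dimensions is the Clifford algebra on $s$ generators.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{pr:descent}
Suppose that the equivalent conditions of Proposition \ref{pr:step} hold. If $CF(L,\rho)$ is smooth, then so is $CF(L',\rho')$.
\end{proposition}

\begin{proof}
Let $A=CF(L,\rho)$, and let $A'$ be the opposite algebra of $CF(L',\rho')$. A strip in $M$ with boundary on $C$ and $L\times L'$ unfolds to a quilted strip with seam on $C$. Allowing inputs on its two outer boundaries makes $\cD$ an $A_\infty$-bimodule over $(A',A)$ \cite{MWW,Fu}. Put $E=\operatorname{RHom}_A(\cD,\cD)$. By \eqref{eq:free}, $E$ is quasi-isomorphic to $A$, and the homomorphism $A'\to E$ induces $\iota$.

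For odd $j$, let $\phi_j$ be the Hochschild cocycle of $A'$ defined by the cycle $Z'$ in \eqref{eq:ZZ}. It represents $\CO(e_j+\kappa_j)$. This class is nilpotent, because $e_j+\kappa_j$ lies in the maximal ideal of $QH(\overline{F'})_{\chi'}$.

Now allow inputs on the outer boundaries in the moduli spaces which define $\Xi_j$. This extends $\Xi_j$ to a pre-morphism of bimodules. The one-dimensional moduli spaces have three kinds of boundary. Breaking of the strip and of the input trees gives the differential of $\Xi_j$. The end at $L'$ gives the endomorphism of $\cD$ induced by $\phi_j$. The end at the seam gives the action of the cochain $\CO_C(Z)$, since the seam carries no inputs, and this cochain is zero. So $\Xi_j$ is a null-homotopy of the endomorphism induced by $\phi_j$.

By adjunction, $A'\to E$ extends to a map of $A'$-bimodules
\[
 \cK_j:=\operatorname{Cone}(\phi_j\colon A'\to A')\longrightarrow E .
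\]
The primitive $y_j$ of the leading term of $\phi_j$ gives a class $\theta_j\in H(\cK_j)$ such that $1,\theta_j$ is a basis of the left $H(A')$-module $H(\cK_j)$. By \eqref{eq:xj}, the class $\theta_j$ maps to $\pm x_j$. Multiplication in $E$ gives a bimodule map
\[
 \cK:=\cK_1\otimes_{A'}\cK_3\otimes_{A'}\dots\otimes_{A'}\cK_{2p-1}\longrightarrow E .
\]
Up to signs, it sends the basis $a\,\theta_I$ of $H(\cK)$ to the basis \eqref{eq:basis}. Hence it is a quasi-isomorphism.

In particular, $E$ is perfect as a left and as a right $A'$-module, so $E\otimes E$ is a perfect $A'$-bimodule. Since $E$ is smooth, it is split-generated by $E\otimes E$. Therefore $\cK$ is a perfect $A'$-bimodule.

Finally, $\operatorname{Cone}(\phi_j^m)$ is an iterated extension of copies of $\cK_j$, and it is isomorphic to $A'\oplus A'[1]$ for large $m$. So $\cK_j$ split-generates $A'$. Applying this to one tensor factor at a time, we see that $\cK$ split-generates $A'$. Hence $A'$ is smooth.
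\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
The points of $QH(F)$ are defined over the algebraic closure of the prime field. By Theorem \ref{th:main1}, so are the local systems $\rho_\chi$. Surjectivity of $\OC$ is unaffected by field extensions, so we may assume that $\K$ is as in Lemma \ref{lm:ext}.

Extend $(u_\chi,n)$ to a reduced point $(\tilde u,N)$. The corresponding Floer algebra is smooth by Lemma \ref{lm:red}, for either sign of the symplectic form. We apply Proposition \ref{pr:descent} to the successive truncations of $\tilde u$. After $N-n$ steps, we find that $A=CF(L_\chi,\rho_\chi)$ is smooth.

Hence the Poincar\'e pairing is non-degenerate on the image $I$ of $\OC$. So $QH_\chi=I\oplus I^\perp$ is a direct sum of ideals. Since $QH_\chi$ is local and $I\ne0$, we get $I=QH_\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:Gr}]
The objects are orthogonal because $QH$ acts on them through different points. The rest of (1) follows from Theorem \ref{th:main2} and Lemma \ref{lm:red}.

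For (2) we argue as \cite{Ca} does for prime $n$. Clifford algebras are intrinsically formal \cite[Section 6]{Sh}, and their Morita class depends only on the parity of the number of generators. So $D^\pi\mathcal F(\Gr(k,n);w)$ is a sum of copies of the derived category of the Clifford algebra on $k(n-k)$ generators. There is one copy for each point with $\chi(c_1)=w$. The Jacobi ring of $W$ is isomorphic to $QH(\Gr(k,n))$, with $W$ corresponding to $c_1$ \cite{MR}. So the singular points of $W^{-1}(w)$ are non-degenerate critical points in $k(n-k)$ variables, indexed by the same set. Each of them contributes one copy of the same category \cite{Dy}.

For (3) we use \cite[Theorem 1.6]{FOOO2}: if the unit $e$ of a field factor of the quantum cohomology has non-zero image in the Floer cohomology of a Lagrangian over the Novikov field, then the Lagrangian is $e$-superheavy. Thus $L_J$ is superheavy for the $J$-th idempotent. Any fiber with non-zero Floer cohomology is superheavy for one of these idempotents, so it meets the corresponding $L_J$. Distinct fibers are disjoint, so it equals $L_J$.
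\end{proof}

\begin{thebibliography}{FOOO2}
\small
\bibitem[Ab]{Ab} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).
\bibitem[AS]{AS} A. Astashkevich and V. Sadov, \emph{Quantum cohomology of partial flag manifolds}, arXiv:hep-th/9401103.
\bibitem[BC1]{BC} P. Biran and O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009).
\bibitem[BC2]{BC2} P. Biran and O. Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).
\bibitem[BK]{BK} P. Biran and M. Khanevsky, \emph{A Floer-Gysin exact sequence for Lagrangian submanifolds}, Comment. Math. Helv. 88 (2013).
\bibitem[Cas]{Ca} M. Castronovo, \emph{Fukaya category of Grassmannians: rectangles}, arXiv:1808.02955.
\bibitem[Caz]{Caz} G. Cazassus, \emph{Equivariant Lagrangian Floer homology via cotangent bundles of $EG_N$}, arXiv:2202.10097.
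\bibitem[ChK]{ChK} L. Chen and E. Kalashnikov, \emph{Hidden critical points of the Eguchi-Hori-Xiong mirror}, arXiv:2612.02828.
\bibitem[CK]{CK} Y. Cho and Y. Kim, \emph{Monotone Lagrangians in flag varieties}, arXiv:1801.07554.
\bibitem[CKO1]{CKO} Y. Cho, Y. Kim and Y.-G. Oh, \emph{Lagrangian fibers of Gelfand-Cetlin systems}, arXiv:1911.04132.
\bibitem[CKO2]{CKO2} Y. Cho, Y. Kim and Y.-G. Oh, \emph{A critical point analysis of Landau-Ginzburg potentials with bulk in Gelfand-Cetlin systems}, arXiv:1911.04302.
\bibitem[CF]{CF} I. Ciocan-Fontanine, \emph{On quantum cohomology rings of partial flag varieties}, Duke Math. J. 98 (1999).
\bibitem[Dy]{Dy} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).
\bibitem[EL]{EL} J. D. Evans and Y. Lekili, \emph{Generating the Fukaya categories of Hamiltonian $G$-manifolds}, J. Amer. Math. Soc. 32 (2019).
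\bibitem[Fu]{Fu} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, arXiv:1706.02131.
\bibitem[FOOO1]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem[FOOO2]{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019).
\bibitem[Ga]{Ga} S. Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.
\bibitem[Gr]{Gr} W. B. Gragg, \emph{The Pad\'e table and its relation to certain algorithms of numerical analysis}, SIAM Rev. 14 (1972).
\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{The Gelfand-Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. 52 (1983).
\bibitem[KiB]{Ki} B. Kim, \emph{On equivariant quantum cohomology}, arXiv:q-alg/9509029.
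\bibitem[KiY]{YK} Y. Kim, \emph{On non-displaceable Lagrangian submanifolds in two-step flag varieties}, arXiv:2308.01636.
\bibitem[KLZ]{KLZ} Y. Kim, S.-C. Lau and X. Zheng, \emph{$T$-equivariant disc potential and SYZ mirror construction}, Adv. Math. 430 (2023).
\bibitem[MR]{MR} B. R. Marsh and K. Rietsch, \emph{The B-model connection and mirror symmetry for Grassmannians}, Adv. Math. 366 (2020).
\bibitem[MWW]{MWW} S. Ma'u, K. Wehrheim and C. Woodward, \emph{$A_\infty$ functors for Lagrangian correspondences}, Selecta Math. 24 (2018).
\bibitem[NNU]{NNU} T. Nishinou, Y. Nohara and K. Ueda, \emph{Toric degenerations of Gelfand-Cetlin systems and potential functions}, Adv. Math. 224 (2010).
\bibitem[NU]{NU} Y. Nohara and K. Ueda, \emph{Floer cohomologies of non-torus fibers of the Gelfand-Cetlin system}, arXiv:1409.4049.
\bibitem[Pe]{Pe} T. Perutz, \emph{A symplectic Gysin sequence}, arXiv:0807.1863.
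\bibitem[Ri]{Ri} K. Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[Sa]{Sa} F. Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, Int. Math. Res. Not. (2021).
\bibitem[Sc]{Sc} F. Schm\"aschke, \emph{Floer homology of Lagrangians in clean intersection}, arXiv:1606.05327.
\bibitem[She]{Sh} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).
\bibitem[Shk]{Shk} D. Shklyarov, \emph{Hirzebruch-Riemann-Roch-type formula for DG algebras}, Proc. Lond. Math. Soc. 106 (2013).
\end{thebibliography}

\end{document}
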